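\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\Oc}{\mathcal O}
\newcommand{\bT}{\mathsf T}
\newcommand{\bA}{\mathsf A}
\newcommand{\bK}{\mathsf K}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sp}{Sp}

\title{Finiteness of Symplectic Resolutions and of 3d Mirror Pairs\\ with a Given Number of Fixed Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
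\maketitle

\begin{abstract}
Two symplectic resolutions related by 3d mirror symmetry have the same number $k$ of torus fixed points, and their $k\times k$ matrices of elliptic stable envelopes are transposes of each other. We prove that for every $k$ there are only finitely many such pairs of varieties, in all dimensions together, up to products with vector spaces. In particular, a symplectic resolution has only finitely many mirrors. This follows from a general theorem: a conical symplectic resolution with Euler characteristic $k$ and no flat factor has dimension at most $2k^2(k-1)^2$ and belongs to a finite list. We also prove a sum rule for the residues of the elliptic stable envelopes of a mirror pair, which bounds the dimension of the mirror from below.
\end{abstract}

\section{Introduction}

\subsection{Symplectic resolutions and 3d mirror symmetry}

A \emph{conical symplectic resolution} is a smooth connected complex variety $X$ with an algebraic symplectic form $\omega$ and a $\C^\times$-action. The map $\pi\colon X\to X_0=\Spec\C[X]$ is required to be projective and birational. The action is required to contract $X_0$ to a point and to scale $\omega$ with a positive weight. Nakajima quiver varieties, smooth hypertoric varieties and cotangent bundles of flag varieties are examples.

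Many of these varieties occur in dual pairs. Following \cite{AO}, Rim\'anyi, Smirnov, Varchenko and Zhou \cite{RSVZ} expressed this duality through elliptic stable envelopes. Let a torus $\bT$, containing the conical action, act on $X$ and scale $\omega$ by a character $\hbar$. Assume that $\bA=(\ker\hbar)^\circ$ has $k<\infty$ fixed points and that $X$ has a polarization. Put $\bK=\Pic(X)\otimes\C^\times$ and choose a chamber in the Lie algebra of $\bA$. The elliptic stable envelopes \cite{AO,Ok} then give a $k\times k$ matrix of functions on $\bT\times\bK$,
\[
U_{I,J}=\frac{\Stab(I)|_J}{\Stab(J)|_J},\qquad I,J\in X^{\bA}.
\]
We use the definition of \cite{RSVZ} with the normalization and chambers made explicit, cf.\ \cite{BR,KS}.

\begin{Definition}\label{def}
Two such varieties $X$, $X'$ form a \emph{3d mirror pair} if:
\begin{enumerate}
\item[(1)] their fixed point sets are identified;
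\item[(2)] there is an isomorphism $\kappa\colon\bT\times\bK\to\bT'\times\bK'$ which preserves $\hbar$, takes $\bA$ to $\bK'$ and $\bK$ to $\bA'$, and under which the chamber of each variety meets the ample cone of the other;
\item[(3)] $U_{I,J}=\epsilon_I\epsilon_J\,\kappa^*U'_{J,I}$ for some signs $\epsilon_I$.
\end{enumerate}
\end{Definition}

Inverting all variables preserves $U'$, so one may equally use a convention with $\hbar\mapsto\hbar^{-1}$.

It is shown in \cite{RSVZ} that the cotangent bundle of the full flag variety is its own mirror. Mirror symmetry is now also known for Langlands dual flag varieties \cite{RW}, hypertoric varieties \cite{SZ} and bow varieties of type $A$ \cite{BR}. Each of these results treats one family. Here we consider the class of all mirror pairs and ask how many there are with a given $k$, and how far $X$ determines $X'$. The definition does not relate the dimensions of $X$ and $X'$, so both questions involve varieties of all dimensions at once.

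\subsection{Finiteness: main results}

We say that $X$ has a \emph{flat factor} if $X\cong\C^2\times Y$ for a conical symplectic resolution $Y$. Isomorphisms are those of algebraic varieties. Every $X$ is the product of a vector space and a resolution without flat factors. Put
\[
\beta(X)=\sum_j j\,\dim H^j(X,\C).
\]
In the next two theorems no Hamiltonian torus or polarization is assumed.

\begin{Theorem}\label{thmdim}
Let $X$ be a conical symplectic resolution without flat factors, with Euler characteristic $k$. Then
\[
\dim X\le2\beta(X)^2\le2k^2(k-1)^2.
\]
\end{Theorem}

\begin{Theorem}\label{thmfin}
For every $k$ there are only finitely many conical symplectic resolutions without flat factors which have Euler characteristic $k$.
\end{Theorem}

If the fixed points are isolated, their number is the Euler characteristic. Condition (1) of Definition \ref{def} therefore already gives the following.

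\begin{Corollary}
Up to flat factors, only finitely many pairs of varieties form a 3d mirror pair with $k$ fixed points. Every $X$ has only finitely many 3d mirrors, up to flat factors.
\end{Corollary}

For a symplectic resolution of a quotient $\C^{2n}/\Gamma$, the number $k$ counts the conjugacy classes of $\Gamma$. Thus Theorem \ref{thmfin} is a geometric analogue of Landau's theorem \cite{La} that finitely many finite groups have a given number of conjugacy classes.

The closest earlier result is due to Namikawa \cite{Na3}: there are finitely many conical symplectic varieties of a given dimension whose coordinate rings are generated in bounded degree. We show that $k$ bounds both of these parameters. The main difficulty is the dimension. Semismallness bounds the central fiber $\pi^{-1}(0)$ in terms of $\dim X$, whereas we need an inequality in the opposite direction, and the central fiber need not be Lagrangian.

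Condition (3) gives a lower bound for the dimension of a mirror. In Section \ref{secsum} we define a $k\times k$ matrix $\Omega_X$ from the residues of $\partial U/\partial\hbar$ at $\hbar=1$.

\begin{Theorem}\label{thmsum}
The matrix $\Omega_X$ is real, symmetric and positive semidefinite. For a 3d mirror pair,
\[
\Omega_X+\epsilon\,\Omega_{X'}\,\epsilon=\tfrac12(\dim X+\dim X')\,\mathrm{Id},\qquad\epsilon=\mathrm{diag}(\epsilon_I).
\]
In particular $\dim X'\ge2\|\Omega_X\|-\dim X$.
\end{Theorem}

We do not prove that a mirror exists or is unique, and we do not list the varieties in Theorem \ref{thmfin}.

\subsection{Hilbert series and twistor lines}

Let $\dim X=2n$, and let $H(t)$ be the Hilbert series of $\C[X]$ for the grading defined by a hyperk\"ahler cone metric. We show that $\Phi(t)=(1-t)^{2n}H(t)$ has two properties. Equivariant K-theory shows that it is a rational function of degree at most $\beta(X)$, whatever $n$ is. Restriction of functions to a twistor line shows that $0\le\Phi\le1$ on $[0,1]$. Markov's inequality then bounds $\Phi'(0)$. For large $n$ this forces $X$ to have almost $2n$ functions of degree one, and these split off a flat factor.

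The metric exists by a recent preprint of Odaka \cite{Od}, which builds on \cite{NO,XZ}. We also need the local $\Sp(1)$-action on the singular cone to have complete orbits, so that the grading is integral. Integrality was conjectured by Namikawa and Odaka and proved by them under additional assumptions \cite{NO}, see also \cite{LL}. Section \ref{sectw} proves what we need. For cones over smooth twistor spaces, the bound on the Hilbert series is due to Semmelmann and Weingart \cite{SW}.

\section{Conical symplectic resolutions}

\subsection{Standard facts}

Let $\dim X=2n>0$ and $R=\C[X]$. We use the following facts, see \cite{BPW,HRV,Ka,Na1,Na2}.
\begin{itemize}
\item $X_0$ is normal, with rational Gorenstein singularities, and $H^{>0}(X,\Oc)=0$. Any algebraic symplectic form on its smooth locus extends to a symplectic form on $X$.
\item $X_0$ has finitely many projective symplectic resolutions. An action of a connected algebraic group on $X_0$ lifts to $X$.
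\item $X$ has no odd cohomology and is homotopy equivalent to the projective variety $\pi^{-1}(0)$.
\end{itemize}
Powers of an ample class show that $H^{2i}(X)\ne0$ exactly for $0\le i\le\dim\pi^{-1}(0)$. Hence
\begin{equation}\label{beta}
\beta(X)\le0+2+\dots+2(k-1)=k(k-1).
\end{equation}

\subsection{The hyperk\"ahler cone}

\begin{Theorem}[{\cite[Corollary 1.3, Propositions 4.1 and 4.2]{Od}}]\label{odaka}
The germ of a symplectic singularity is isomorphic to the germ at the vertex of an affine variety $C$ with a good torus action and a weak Ricci-flat K\"ahler cone metric. On the smooth locus this metric is hyperk\"ahler, and its holomorphic symplectic form is algebraic.
\end{Theorem}

We recall what a weak cone metric is. It is a smooth cone metric on the smooth locus, with radius $r$ and K\"ahler potential proportional to $r^2$. The Euler field $e=r\partial_r$ and the Reeb field $ie$ come from the torus, and nonconstant homogeneous functions have positive real degree for $e$. The function $r$ is bounded above and below by positive multiples of a continuous function on $C$ which is homogeneous of degree one and positive off the vertex.

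Apply the theorem to $(X_0,0)$. Then $C\cong X_0$. Indeed, the maximal tori in the pro-algebraic automorphism group of the completed local ring are conjugate. So we may assume that the two positive gradings commute, and then both coordinate rings are spanned by the common eigenvectors.

In Sections \ref{sectw} and \ref{secfin} we identify $X_0$ with $C$ and replace $\omega$ by the parallel form. It has degree $2$ for $e$, and the Riemannian volume form is a constant multiple of $\omega^n\wedge\bar\omega^n$.

\section{Twistor lines}\label{sectw}

Let $S\subset X_0$ be the union of the singular locus and the vertex, and put $M=X_0\setminus S$. The set $S$ has codimension at least two. Choose regular functions $f=(f_1,\dots,f_l)$ with common zero set $S$, and put $\psi=\log|f|^2$. Integrals are taken over subsets of $M$ with respect to the Riemannian volume.

\subsection{Two integral estimates}

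We use the Chern--Levine--Nirenberg inequality in the following form \cite[Appendix A.3]{DS}. Let $T$ be a closed positive current, $v$ a plurisubharmonic function, and $u$ a bounded plurisubharmonic function. Then the local masses of $(dd^cu)^m\wedge T$ and $v\,(dd^cu)^m\wedge T$ are at most a constant times $\|u\|_\infty^m$ times the masses of $T$ and $vT$, respectively, on a larger set. It applies to $u=r^2$. Indeed, $X_0$ is normal, so $r^2$ is locally the restriction of a bounded plurisubharmonic function on an ambient affine space.

\begin{Lemma}\label{est}
For every $a>0$ we have $\int_{r<a}\bigl(|d\psi|^2+|df|^4\bigr)<\infty$.
\end{Lemma}

\begin{proof}
Rescale $f$ so that $\psi<-2$ on $\{r<4a\}$. Let $\chi=\chi(r)\ge0$ be smooth, equal to $1$ for $r\le a$ and to $0$ for $r\ge2a$. Both $d\chi$ and $\Delta\chi$ are bounded.

\emph{Step 1: integration by parts.} The function $v=-\log(-\psi)$ satisfies $dd^cv\ge dv\wedge d^cv$. By the inequality above, $dv$ is square integrable on $\{r<3a\}$. Functions of $v/m$ therefore give cutoffs which vanish near $S$, tend to $1$ as $m\to\infty$, and have gradients tending to $0$ in $L^2$.

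With these cutoffs, the Caccioppoli inequality shows that a bounded smooth subharmonic function on $M\cap\{r<3a\}$ has square integrable gradient and integrable Laplacian on $\{r<2a\}$. Green's formula then holds for such functions with no boundary term at $S$. In particular $df\in L^2$ on bounded sets.

\emph{Step 2: the term $d\psi$.} Put $\psi_\varepsilon=\log(|f|^2+\varepsilon)$. By Step 1,
\[
2\int\chi|d\psi_\varepsilon|^2=\int\psi_\varepsilon^2\,\Delta\chi-2\int\chi\,\psi_\varepsilon\Delta\psi_\varepsilon .
\]
The first term on the right is bounded as $\varepsilon\to0$, because the volume form is smooth on $X$ and $\psi$ has logarithmic singularities there.

Since $S$ has codimension at least two, the currents $\psi_\varepsilon\,dd^c\psi_\varepsilon\wedge[X_0]$ converge weakly \cite[Chapter III, Theorem 4.5 and Proposition 4.9]{De}. They are negative, so their local masses are bounded. The measure $\psi_\varepsilon\Delta\psi_\varepsilon\,d\mathrm{vol}$ is a constant multiple of $\psi_\varepsilon\,dd^c\psi_\varepsilon\wedge(dd^cr^2)^{2n-1}$. The Chern--Levine--Nirenberg inequality thus bounds the second term. Fatou's lemma gives $d\psi\in L^2$.

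\emph{Step 3: the term $df$.} We take difference quotients of the potential along automorphisms, as in \cite{BT}. Let $g$ be one of the $f_i$ and $V$ its Hamiltonian vector field. Since $\omega$ is parallel, $|V|$ is a constant multiple of $|dg|$. The field $V$ is regular on $X_0$. Its flow $\varphi_\zeta$ is therefore defined on $\{r<3a\}$ for small $\zeta\in\C$, and it preserves $M$ and the volume.

The forms $dd^c(r^2\circ\varphi_\zeta)$ and $dd^cr^2$ have the same determinant. The inequality of arithmetic and geometric means gives $\Delta(r^2\circ\varphi_\zeta)\ge\Delta r^2$. Hence
\[
w_\varepsilon=\frac1{2\pi\varepsilon^2}\int_0^{2\pi}\bigl(r^2\circ\varphi_{\varepsilon\exp(i\theta)}-r^2\bigr)\,d\theta
\]
is bounded and subharmonic for each small $\varepsilon$. By Jensen's formula, $w_\varepsilon$ is a fixed positive multiple of a weighted average of $|dg|^2\circ\varphi_\zeta$ over $|\zeta|<\varepsilon$. So $w_\varepsilon\ge0$, the integrals $\int_{r<2a}w_\varepsilon$ are bounded uniformly in $\varepsilon$, and $w_\varepsilon$ tends pointwise to a positive multiple of $|dg|^2$.

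Put $v=|g|^2-\sup_{r<3a}|g|^2\le0$, so that $\Delta v=2|dg|^2$. By Step 1,
\[
0\ge\int\chi^2v\,\Delta w_\varepsilon=\int w_\varepsilon\,\Delta(\chi^2v)\ge\int_{r<2a}w_\varepsilon\bigl(\chi^2|dg|^2-c\bigr),
\]
with $c$ independent of $\varepsilon$. Fatou's lemma gives $dg\in L^4$.
\end{proof}

\begin{Lemma}\label{disc}
Let $u>0$ be a smooth function on an open disc in $\mathbb R^2$, with $\nabla u\in L^4$ and $\nabla\log u\in L^2$. Then $\inf u>0$.
\end{Lemma}

\begin{proof}
By Morrey's inequality, $u$ is H\"older continuous of exponent $1/2$ on the closed disc. If $u(y_0)=0$, then $u^{-4}\ge c|y-y_0|^{-2}$ is not integrable. But $\log u\in W^{1,2}$, so all powers of $u$ are integrable by Trudinger's inequality.
\end{proof}

\subsection{Complete orbits}

The quaternions $\HH=\C\oplus\C j$ act on the tangent spaces of $M$. Since $\nabla e=\mathrm{Id}$, the fields $V_y=ye$, $y\in\HH$, define a local left action of $\HH^\times$, see \cite{Sw}. For imaginary $y$ they preserve the metric and $r$. The fields $V_1$ and $V_i$ are complete.

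\begin{Proposition}\label{orbit}
For almost every $x\in M$, the local orbit map of $x$ extends to a map $\iota\colon\HH^\times\to M$. The degrees of homogeneous functions are integers.
\end{Proposition}

\begin{proof}
Let $\Sigma_x\subset\C j$ be the set of $y$ for which the flow of $V_y$ from $x$ exists up to time one, and let $\Gamma_x(y)$ be the endpoint. The set $\Sigma_x$ is open and star-shaped, and $\Gamma_x$ has derivative of norm at most $r(x)$.

For fixed $y$, the map $x\mapsto\Gamma_x(y)$ is injective and preserves $r$ and the volume. By Lemma \ref{est} and Fubini's theorem, for almost every $x$ the function $(|d\psi|^2+|df|^4)\circ\Gamma_x$ is integrable on bounded subsets of $\Sigma_x$. Fix such an $x$.

Let $B\subset\Sigma_x$ be an open disc centered at $0$. Lemma \ref{disc}, applied to $|f|\circ\Gamma_x$, shows that $\Gamma_x(B)$ lies in a compact subset of $M$. The flows can then be continued, so $\Sigma_x$ contains a larger disc. Hence $\Sigma_x=\C j$.

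The fields $(yg,V_y)$ with imaginary $y$ span a foliation of $\Sp(1)\times M$. Let $\mathcal L$ be the leaf through $(1,x)$. It projects to $\Sp(1)$ by a local diffeomorphism. Write $\rho_\theta$ for the flow of $V_i$, and consider the map
\begin{equation}\label{param}
(\theta,y)\mapsto\bigl(\exp(i\theta)\exp y,\ \rho_\theta\Gamma_x(y)\bigr)\in\mathcal L,\qquad\theta\in\mathbb R,\quad|y|\le\pi/2.
\end{equation}
For $|y|=\pi/2$ we have $\exp y=2y/\pi$. Therefore $\theta\mapsto\Gamma_x(\exp(i\theta)y)$ is an integral curve of $V_i$, that is,
\begin{equation}\label{circle}
\Gamma_x(\exp(i\theta)y)=\rho_\theta\Gamma_x(y).
\end{equation}
In particular $\rho_{2\pi}$, which acts on $\mathcal L$ over $\Sp(1)$, has a fixed point. As $\mathcal L$ is connected, $\rho_{2\pi}$ is the identity on $\mathcal L$.

The first component of \eqref{param} maps onto $\Sp(1)$. It identifies only points related by $\theta\mapsto\theta+2\pi$, or by the rotation in \eqref{circle} when $|y|=\pi/2$. Thus \eqref{param} descends to a section $\Sp(1)\to\mathcal L$. Extending it by dilations gives $\iota$.

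Finally, $\rho_{2\pi}$ fixes almost every point, so it is the identity. This means that all degrees are integers.
\end{proof}

From now on $R=\bigoplus_{m\ge0}R_m$ has this grading, and $\C^\times$ acts on $X$ accordingly. The form $\omega$ has weight $2$. Put
\[
H(t)=\sum_m\dim R_m\,t^m,\qquad\Phi(t)=(1-t)^{2n}H(t).
\]

\subsection{An upper bound for the Hilbert series}

\begin{Proposition}\label{upper}
Let $x$ be as in Proposition \ref{orbit}. A nonzero $g\in R_m$ vanishes at $x$ to order at most $m$. Consequently $0\le\Phi(t)\le1$ on $[0,1]$, and $d\colon R_1\to T_x^*M$ is injective.
\end{Proposition}

\begin{proof}
Identify $\HH^\times$ with $\C^2\setminus0$ using left multiplication by $\C$. Then $\iota$ is a $\C^\times$-equivariant holomorphic immersion. Its projectivization is a twistor line.

Since $\nabla e=\mathrm{Id}$, contraction with $e$ annihilates the curvature form. This form is invariant under unit quaternions, so contraction with any $V_y$ annihilates it too. Thus $\iota^*TM$ is flat, and its subbundle $\HH e$ is parallel. As $\C^2\setminus0$ is simply connected, the normal bundle of $\iota$ has a basis of parallel sections. They are holomorphic, and they have weight one because $\nabla e=\mathrm{Id}$. So the normal bundle descends to $\Oc(1)^{\oplus(2n-2)}$ on $\PP^1$.

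Let $p$ be the generic order of vanishing of $g$ along $\iota$. The $p$-th normal derivative of $g$ is a nonzero section of a sum of copies of $\Oc(m-p)$. It vanishes at any point to order at most $m-p$. Hence $g$ vanishes at $x$ to order at most $m$.

By homogeneity, $g$ is determined by its $m$-jet on a hypersurface through $x$ transverse to $e$. So $\dim R_m\le\binom{m+2n-1}{m}$, which gives the bound on $\Phi$. If $g\in R_1$ and $dg(x)=0$, then $g(x)=0$ by Euler's identity, and therefore $g=0$.
\end{proof}

\section{Finiteness of symplectic resolutions}\label{secfin}

\subsection{The denominator of the Hilbert series}

Let $F$ run over the components of $X^{\C^\times}$. They are smooth and projective. The form $\omega$ pairs the tangent weights $w$ and $2-w$ along $F$, so the weights along $F$ sum to $2n$. Let $n_F^+$ and $n_F^-$ be the numbers of positive and negative weights. The Bia\l ynicki-Birula decomposition gives
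\begin{equation}\label{bb}
H^*(X)\cong\bigoplus_FH^{*-2n_F^-}(F).
\end{equation}
In particular $F$ has no odd cohomology. Write $\beta=\beta(X)$.

\begin{Proposition}\label{denom}
There is a polynomial $D(t)$ of degree $\beta$, a product of cyclotomic polynomials with $D(1)\ne0$, such that $D(t)\Phi(t)$ is a polynomial. If the largest tangent weight $w_{\max}$ is at least $2$, then the cyclotomic polynomial of order $w_{\max}$ divides $D$.
\end{Proposition}

\begin{proof}
Let $K$ and $K_c$ denote circle-equivariant topological K-theory with complex coefficients, with arbitrary and with compact supports. The attracting cells filter $K(X)$ and $K_c(X)$. By the Thom isomorphism, the quotients in both cases are the modules $K(F)$, and all odd groups vanish. So both are free of rank $k$ over $\C[t^{\pm1}]$.

The restriction maps to $\bigoplus_FK(F)$ are triangular. For $K(X)$ the diagonal blocks are multiplication by the Euler classes of the negative normal bundles. For $K_c(X)$ they are multiplication by the Euler classes of the positive ones. Hence the determinant of $K_c(X)\to K(X)$ is, up to a unit,
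\[
E(t)=\prod_F\left(\frac{\prod_{w>0}(1-t^w)}{\prod_{w<0}(1-t^{-w})}\right)^{\chi(F)}.
\]
It follows that $E$ is a polynomial. Its degree is $2nk$, and its order at $t=1$ is $\sum_F\chi(F)(n_F^+-n_F^-)$. Let $D$ be obtained from $E$ by removing all factors $1-t$. Then
\[
\deg D=\sum_F\chi(F)\bigl(\dim F+2n_F^-\bigr)=\beta,
\]
by \eqref{bb} and Poincar\'e duality on $F$.

By Cramer's rule, $E(t)[\Oc_X]$ comes from $K_c(X)$. Applied to a class with compact support, the holomorphic Lefschetz formula gives its index, which is a Laurent polynomial. Applied to $\Oc_X$ it gives $H(t)$. So $EH$ is a polynomial. Since $\Phi$ is regular at $t=1$, so is $D\Phi$.

Finally, every negative weight has absolute value at most $w_{\max}-2$. So a primitive root of unity of order $w_{\max}$ is a zero of the numerator of $E$ and not of its denominator.
\end{proof}

\subsection{The bound on the dimension}

\begin{Proposition}\label{linear}
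We have $\dim R_1\ge2n-\beta^2$.
\end{Proposition}

\begin{proof}
The canonical module of $R$ is generated by $\omega^n$, of degree $2n$. Hence $H(1/t)=t^{2n}H(t)$, that is, $\Phi(1/t)=\Phi(t)$. So $D$ and $D\Phi$ are palindromic polynomials of even degree $\beta$ with constant term $1$. Put $s=t/(1+t)^2$. Then
\[
Q(s)=\frac{D(t)}{(1+t)^\beta},\qquad P(s)=\frac{D(t)\Phi(t)}{(1+t)^\beta}
\]
are polynomials in $s$ of degree at most $\beta/2$. Pairing conjugate roots of $D$ gives
\[
Q(s)=\prod_{i=1}^{\beta/2}(1-c_is),\qquad0\le c_i<4.
\]
Thus $Q'(0)\le0$, and $0<Q\le1$ on $[0,1/4]$. This interval corresponds to $t\in[0,1]$, so $0\le P\le1$ on it by Proposition \ref{upper}.

Markov's inequality says that a polynomial of degree $m$ with values in $[0,1]$ on an interval of length $\ell$ has derivative at most $m^2/\ell$ in absolute value there. Therefore
\[
-\beta^2\le P'(0)=\Phi'(0)+Q'(0)\le\Phi'(0)=\dim R_1-2n.\qedhere
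\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdim}]
The Poisson bracket has degree $-2$, so it takes constant values on $R_1$. Suppose that $\{g_1,g_2\}=1$ for some $g_1,g_2\in R_1$. Their Hamiltonian vector fields commute and have degree $-1$, so they are locally nilpotent on $R$. They define an action of the additive group $\C^2$ on $X$, which translates the values of $(g_1,g_2)$. Then $X\cong\C^2\times Y$, where $Y=\{g_1=g_2=0\}$ is a conical symplectic resolution. This is excluded.

Hence the bracket vanishes on $R_1$. By Proposition \ref{upper}, $R_1$ embeds in $T_x^*M$ as an isotropic subspace, so $\dim R_1\le n$. Proposition \ref{linear} gives $n\le\beta^2$, and \eqref{beta} completes the proof.
\end{proof}

\subsection{The bound on the generators}

We use two published results.
\begin{itemize}
\item (Koll\'ar \cite{Ko}.) Let $(W,B)$ be a projective klt pair of dimension $m$. Let $L$ be a nef Cartier divisor such that $L-K_W-B$ is nef and big. Then $2(m+2)!(m+1)L$ is base point free.
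\item (Namikawa \cite{Na3}.) For given $n$ and $N$, there are finitely many conical symplectic varieties of dimension $2n$ whose coordinate ring is generated in degrees at most $N$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thmfin}]
By Theorem \ref{thmdim}, $n$ is bounded in terms of $k$. By Proposition \ref{denom} and \eqref{beta}, so is $w_{\max}$.

Let $W=(X\setminus\pi^{-1}(0))/\C^\times$. It is a projective variety with quotient singularities, and with its orbifold divisor $B$ it forms a klt pair. If a point has stabilizer of order $m$, then some nonzero tangent weight at its limit point is divisible by $m$. So $m\le w_{\max}$, and $L=\Oc(w_{\max}!)$ is Cartier.

The class $\Oc(1)$ is nef and big, being the birational pullback of an ample class on $\operatorname{Proj}R$. The form $\omega^n$ gives $-K_W-B=\Oc(2n)$. By Koll\'ar's theorem there is an $N$, bounded in terms of $k$, such that the elements of $R_N$ have no common zero on $X_0\setminus0$.

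Choose $2n$ general elements of $R_N$. They form a regular sequence, since $R$ is Cohen--Macaulay. The quotient has Hilbert series $(1-t^N)^{2n}H(t)$, a polynomial of degree $2nN-2n$. So $R$ is generated in degrees at most $2nN$. By Namikawa's theorem there are finitely many possible $X_0$, and each has finitely many projective symplectic resolutions.
\end{proof}

\subsection{Examples}

\textbf{The case $X=T^*\PP^1$.} Here $k=\beta=2$, $D=(1+t)^2$ and $\Phi=(1+t^2)/(1+t)^2$. Thus $P(s)=1-2s$, and $-P'(0)=\dim X$.

\textbf{Quivers with loops.} Take the Nakajima variety of the quiver with one vertex and $g$ loops, with dimension $2$ and framing $1$. Remove the factor $\C^{2g}$ of traces. The result has dimension $6g-4$ and central fiber $\PP^{2g-1}$. So $\dim X=3k-4$, and the central fiber is not Lagrangian for $g\ge2$. We do not know whether a linear bound in $k$ holds in general.

\textbf{The role of the hypotheses.} The conical Calabi--Yau threefolds $xy=z^2-w^{2m}$ are pairwise nonisomorphic, and all have crepant resolutions with Euler characteristic $2$. The orbifolds $[\C^{2n}/\pm1]$ all have orbifold Euler characteristic $2$. So Theorem \ref{thmfin} needs both the symplectic form and smoothness.

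\section{Elliptic stable envelopes and the sum rule}\label{secsum}

We return to the setting of Definition \ref{def}. This section is independent of Sections \ref{sectw} and \ref{secfin}. Fix a generic cocharacter $\xi$ of $\bA$ in the chamber and a generic ample cocharacter $\eta$ of $\bK$. For a mirror pair, choose them so that on $X'$ they play the opposite roles. We restrict the equivariant and K\"ahler parameters to $\xi(x)$ and $\eta(y)$, with $x,y\in\C^\times$.

\subsection{Positivity of the classical $r$-matrix}

Let $Z$ be a component of the fixed locus of a finite subgroup of $\xi(\C^\times)$, of dimension $2m$. We work equivariantly for $\xi$ and the conical action. Let $u$ be the equivariant parameter of $\xi$ and $h$ the weight of $\omega$. Let $Z_+$ and $Z_-$ be the closed sets of points which have a limit as $x\to0$ and $x\to\infty$, respectively.

The components of $Z_+$ are the closures of the $m$-dimensional attracting cells. Their restrictions to the fixed points form a triangular matrix. So their rational span has a unique basis $s_I$ with $s_I|_J=\delta_{I,J}\,\mathrm{eu}_J$ at $h=0$, where $\mathrm{eu}_J$ is the Euler class of the repelling part of $T_JZ$. These are the cohomological stable envelopes of \cite{MO}, up to sign. Write
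\[
\frac{s_I|_J}{\mathrm{eu}_J}=\delta_{I,J}-c_{I,J}\frac hu+O(h^2),\qquad
\mathsf r_Z=c+c^{T}+\mathrm{diag}\Bigl(\sum_{i=1}^m\frac1{\alpha_i(I)}\Bigr),
\]
where the $\alpha_i(I)$ are the positive $\xi$-weights of $T_IZ$. Note that $c_{I,I}=0$. For $m=0$ we have $\mathsf r_Z=0$.

\begin{Lemma}\label{psd}
The matrix $\mathsf r_Z$ is positive semidefinite.
\end{Lemma}

\begin{proof}
Let $m>0$ and $\gamma=\sum v_Is_I$ with real $v_I$. Dual tangent weights sum to $h$, so localization gives
\begin{equation}\label{loc}
(-1)^m\int_Z\gamma^2=v^Tv-\frac hu\,v^T\mathsf r_Zv+O(u^{-2}).
\end{equation}
Let $Y$ be the zero set of the moment map of $\xi$ in the orbifold $(Z\setminus Z_-)/\xi(\C^\times)$. It is an orbifold of dimension $2p$, where $p=m-1$. It is projective over an affine cone, with central fiber $Y_c=(Z_+\setminus Z_-)/\xi(\C^\times)$ of dimension $p$. The cycle $\gamma$ descends to a cycle $\bar\gamma$ on $Y_c$.

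Embed $\pi(Z_+)$ equivariantly in a vector space $V$ with positive $\xi$-weights. The class $\gamma^2$ pushes forward to $G(u,h)[V]$, and $\int_Z\gamma^2=G/\mathrm{eu}(V)$. The coefficient of $u^{-1}$ in this expression is the integral of $G$ over the weighted projective space of $V$. This integral is the equivariant self-intersection of $\bar\gamma$ in $(Z\setminus Z_-)/\xi(\C^\times)$. The normal bundle of $Y$ there has Euler class $h$. Comparing with \eqref{loc} gives
\[
v^T\mathsf r_Zv=(-1)^p(\bar\gamma\cdot\bar\gamma)_Y .
\]

To determine the sign we use the limit argument of \cite{dCM}. Let $\bar Y$ be the quotient of $(Y\times\C)\setminus(Y_c\times0)$ by the conical action. It is a projective orbifold compactifying $Y$, with nef boundary class $L$. Since $Y_c\times0$ has codimension $p+1$, we have $H^i(\bar Y)=H^i_{\C^\times}(Y)$ for $i\le2p$, and $L$ acts as the equivariant parameter.

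The cohomology $H^*(Y)=H^*(Y_c)$ is pure, so $H^*_{\C^\times}(Y)$ is free. Thus $L\colon H^{2p-2}(\bar Y)\to H^{2p}(\bar Y)$ is injective, and dually $L\colon H^{2p}(\bar Y)\to H^{2p+2}(\bar Y)$ is surjective. As $L\bar\gamma=0$, the class $\bar\gamma$ is a limit of real $(p,p)$-classes which are primitive for ample classes tending to $L$. The Hodge--Riemann relations give $(-1)^p\bar\gamma^2\ge0$.
\end{proof}

\subsection{Residues of elliptic stable envelopes}

Let $\vartheta$ be the odd theta function of $\C^\times/q^{\mathbb Z}$, and put
\[
\phi(x,y)=\frac{\vartheta'(1)\vartheta(xy)}{\vartheta(x)\vartheta(y)}.
\]
We use the following properties of $\Stab(I)$ \cite{AO,Ok}. Up to a twist by a line bundle from the base, it is a section of $\Theta(T^{1/2})\otimes\mathcal U$. Here $\mathcal U$ has the automorphy of $\phi(\mathcal M,y)$, where $\mathcal M$ is the line bundle given by $\eta$. The section is supported on the attracting set, and $\Stab(I)|_I$ is the product of $\vartheta$ over the repelling weights. For generic $y$ it is regular near $\hbar=1$.

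If $I\ne J$ and $U_{I,J}\ne0$, then the $\xi$-weight $\nu$ of $\mathcal M|_I/\mathcal M|_J$ is positive. At $\hbar=1$ the factors of automorphy of $U_{I,J}$ are
\begin{equation}\label{aut}
y^\nu\ \text{ for }x\mapsto qx,\qquad x^\nu\ \text{ for }y\mapsto qy .
\end{equation}

\begin{Lemma}\label{local}
At $\hbar=1$ we have $U=\mathrm{Id}$. The matrix $G(x,y)=\partial U/\partial\hbar|_{\hbar=1}$ has at most simple poles in $x$. They lie over torsion points, and their residues are holomorphic in $y$.

At a root of unity $\zeta$, the residue of $G\,dx/x$ is block diagonal with respect to the components $Z$ of $X^{\xi(\zeta)}$. The block of $Z$ is $-c$ conjugated by a diagonal matrix of signs.
\end{Lemma}

\begin{proof}
Near a point $x=x_0$, $\hbar=1$, elliptic cohomology is the equivariant cohomology of a fixed locus, with analytic coefficients in $(u,h)$. This locus is $X^{\bA}$ unless $x_0$ has finite order in the elliptic curve. In that case it is the fixed locus of the subgroup of that order. Let $Z$ be a component, of dimension $2m$.

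Trivialize the line bundle locally, so that $\Stab(I)$ becomes a class $\gamma_I$ supported on $Z_+$. Its expansion begins in degree at least $m$, and the term of degree $m$ is a combination of the $s_J$. For $J\in Z$ we have $\gamma_J|_J=b_J\,\mathrm{eu}_J$, where $b_J$ is holomorphic and nonzero, also at nongeneric $y$. Thus
\[
U_{I,J}=\frac{\gamma_I|_J}{b_J\,\mathrm{eu}_J}
\]
is regular in $u$ at $h=0$. This holds at every $x_0$, so \eqref{aut} forces $U=\mathrm{Id}$ at $\hbar=1$.

It follows that the term of degree $m$ of $\gamma_I$ is $b_Is_I$ if $I\in Z$, and zero otherwise. Terms of higher degree contribute no pole to $G$. So $G_{I,J}$ has at most a simple pole, with residue $-(b_I/b_J)c_{I,J}$ when $I,J\in Z$.

For $x_0=\zeta$ we may use the trivialization given by $(\det T^{1/2})^{1/2}$. At $u=h=0$ we then have
\[
b_J^2=\mathrm{const}\cdot\det T_J^{1/2}(\zeta)^{-1}\prod_w\vartheta(w(\zeta))^2,
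\]
where $w$ runs over the repelling weights normal to $Z$. The normal weights come in inverse pairs, and $\vartheta(w)^2=\vartheta(w^{-1})^2$. So this expression is constant along $Z$, and $b_I/b_J=\pm1$.
\end{proof}

We now define
\[
(\Omega_X)_{I,I}=\tfrac12\dim X,\qquad
(\Omega_X)_{I,J}=-\sum_{|x|=1}\Res\,(G_{I,J}+G_{J,I})\frac{dx}x\quad(I\ne J).
\]

\subsection{Proof of the sum rule}

\begin{proof}[Proof of Theorem \ref{thmsum}]
An attracting direction of $\xi$-weight $\alpha$ is fixed by exactly $\alpha$ roots of unity. For each of them it contributes $1/\alpha$ to the diagonal of the corresponding $\mathsf r_Z$. By Lemma \ref{local}, $\Omega_X$ is therefore the sum, over all $\zeta$ and $Z$, of the matrices $\mathsf r_Z$ conjugated by signs. It is positive semidefinite by Lemma \ref{psd}.

The sum rule is clear on the diagonal. By condition (3), it remains to prove that
\begin{equation}\label{res}
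\sum_{|x|=1}\Res\,G_{I,J}\frac{dx}x+\sum_{|y|=1}\Res\,G_{I,J}\frac{dy}y=0
\end{equation}
whenever $I\ne J$ and $U_{I,J}\ne0$.

Consider a pole $x_0$ with $|q|<|x_0|\le1$. Its residue is holomorphic in $y\in\C^\times$ and is multiplied by $x_0^\nu$ under $y\mapsto qy$. Hence $x_0^\nu=q^l$ for some $l=l(x_0)$ with $0\le l<\nu$, and the residue is $a_{x_0}y^l$ for a constant $a_{x_0}$. Therefore
\[
G_{I,J}=\sum_{x_0}a_{x_0}\,y^{l(x_0)}\,\phi\bigl(x/x_0,\,y^{-\nu}\bigr),
\]
since the difference is holomorphic in $x$ and has the automorphy \eqref{aut}.

On $|y|=1$, the term of $x_0$ has poles at the $\nu$-th roots of unity $\zeta$, with residues $-a_{x_0}\zeta^l/\nu$. Their sum is $-a_{x_0}$ if $l=0$, and zero otherwise. But $l=0$ exactly when $|x_0|=1$. This proves \eqref{res}. The last assertion of the theorem follows because $\Omega_{X'}$ is positive semidefinite.
\end{proof}

\begin{Example}
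For $X=X'=T^*\PP^1$, take the matrix in \cite[Section 3.5]{RSVZ} with $x=z_2/z_1$ and $y=\mu_1/\mu_2$. It gives
\[
U_{2,1}=\frac{\vartheta(\hbar)\vartheta(x/y)}{\vartheta(x)\vartheta(1/y)},\qquad G_{2,1}=\phi(x,1/y).
\]
Hence
\[
\Omega_X=\begin{pmatrix}1&-1\\-1&1\end{pmatrix},\qquad\Omega_{X'}=\begin{pmatrix}1&1\\1&1\end{pmatrix}.
\]
Their sum is $2\,\mathrm{Id}$, and the lower bound for $\dim X'$ is attained.
\end{Example}

\end{document}
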